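\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=30truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
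\newcommand{\1}{\mathbf{1}}
\newcommand{\tl}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Endoscopic transfer and the growth of cohomology]{Endoscopic transfer and the growth of cohomology of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exact order of growth of the multiplicity of every cohomological representation of $\Sp_{2g}(\R)$ in the congruence towers $\Gamma(Mp^\ell)$, for $p \geq 5$ and $M$ sufficiently divisible.
This gives the order of growth of all $L^2$-Betti numbers of Siegel modular varieties of any genus in these towers.
The main step is a bound for the fixed vectors in $A$-packets of quasi-split classical groups which is uniform in the $A$-parameter.
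Its proof combines the endoscopic method of Atobe--Ciubotaru with a uniform estimate for twisted characters of $\GL_N$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the rate at which the multiplicity of a fixed unitary representation grows in a tower of congruence subgroups.
For a discrete series it grows like the volume, and for the trivial representation it is constant.
Sarnak and Xue \cite{SX} proposed an upper bound which interpolates between these two cases.
The true order of growth is expected to be smaller in general, and to be governed by Arthur's parameters.
We find it for all cohomological representations of $\Sp_{2g}(\R)$.

The main difficulty is local.
Conjectures on wavefront sets predict how fast the spaces of fixed vectors grow in {\it one} $p$-adic $A$-packet.
In a congruence tower the packet changes with the level, so one needs an estimate which is uniform over {\it all} packets.
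We obtain it from the method by which Atobe and Ciubotaru \cite{AC} study wavefront sets.

In this section we fix notation, state the results (Theorems \ref{main} and \ref{local}), and describe their proofs.

\subsection{Cohomological representations}\label{sec.coh}
Let $\Gamma(M) \subset \Sp_{2g}(\Z)$ be the principal congruence subgroup of level $M$.
For an irreducible unitary representation $\pi$ of $\Sp_{2g}(\R)$, set
\[
m(\pi,M) = \dim \mathrm{Hom}_{\Sp_{2g}(\R)}\bigl(\pi, L^2(\Gamma(M) \backslash \Sp_{2g}(\R))\bigr).
\]
We call $\pi$ \emph{cohomological} if it has nonzero relative Lie algebra cohomology with coefficients in some finite-dimensional representation.

Write $S_d$ for the $d$-dimensional irreducible representation of $\SL_2(\C)$.
An $A$-parameter $\psi \colon W_\R \times \SL_2(\C) \to \SO_{2g+1}(\C)$ with regular integral infinitesimal character has the form
\begin{equation}\label{AJ}
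\psi = \bigoplus_{d \geq 1} \phi_d \boxtimes S_d.
\end{equation}
Here $\phi_d$ is a sum of $m_d \geq 0$ distinct irreducible two-dimensional representations, together with one quadratic character for exactly one value $d = d_0$, which is odd.
By \cite{AMR}, Arthur's packet $\Pi_\psi$ is the packet of Adams--Johnson \cite{AJ}.
These packets exhaust the cohomological representations.
Put
\[
\beta_d = \begin{cases} m_d(m_d+1) & \text{if $d$ is even or $d=d_0$},\\ m_d^2 & \text{otherwise},\end{cases}
\]
and define
\begin{equation}\label{E}
E(\psi) = g^2 - \Bigl(\frac{d_0-1}{2}\Bigr)^2 - \sum_d m_d\frac{d(d-1)}{2} + \sum_d \beta_d,
\qquad
E(\pi) = \max_{\psi \,:\, \pi \in \Pi_\psi} E(\psi).
\end{equation}
In the notation of Vogan--Zuckerman \cite{VZ}, the maximum runs over the realizations $\pi \cong A_\q(\lambda)$.
If $\q$ has Levi subgroup $\Sp_{2e}(\R) \times \prod_j \mathrm{U}(a_j,b_j)$, then $d_0 = 2e+1$ and $m_d = \#\{j \mid a_j+b_j = d\}$.

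\subsection{$A$-packets and fixed vectors}
Let $F$ be a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$, and $|\varpi| = q^{-1}$.
Let $H$ be a symplectic or quasi-split special orthogonal group over $F$, written in a symplectic or orthogonal basis.
Let $K_\ell \subset H(F)$ be the group of matrices congruent to $1$ modulo $\varpi^\ell$.
We write $\nu(\cdot)$ for the number of positive roots of a reductive group or Lie algebra.

Let $N$ be the dimension of the standard representation of $H^\vee$.
An $A$-parameter $\psi$ for $H(F)$ gives a self-dual representation $\pi_\psi$ of $\GL_N(F)$ and a packet $\Pi_\psi$ \cite[Theorem 2.2.1]{Ar}.
For an open compact subgroup $K \subset H(F)$, set
\[
n(\psi,K) = \sum_{\pi \in \Pi_\psi} \dim \pi^K.
\]
The \emph{level} $\lev(\pi)$ of an irreducible representation of $\GL_N(F)$ is the least $\ell \geq 1$ such that $1+\varpi^\ell M_N(\OO)$ fixes a nonzero vector.
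The level of a subquotient of $\pi_1 \times \dots \times \pi_r$ is the largest of the $\lev(\pi_i)$.
We put $\lev(\psi) = \lev(\pi_\psi)$.

For a partition $\dd = (d_1 \geq d_2 \geq \cdots)$ of $N$, set $\alt(\dd) = d_1-d_2+d_3-\cdots$ and
\[
b(\dd) = \frac14\Bigl(\sum_i d_i^2 + (-1)^N\alt(\dd) - 2\lfloor N/2 \rfloor\Bigr).
\]
Let $\dd(\psi)$ be the partition of $N$ given by the restriction of $\psi$ to Arthur's $\SL_2(\C)$, and define
\[
\delta(\psi) = \nu(H) - b(\dd(\psi)).
\]
One can check that $2\delta(\psi)$ is the dimension of the Spaltenstein dual orbit appearing in Jiang's conjecture (cf.\ \cite[Section 4]{LS}). We will not use this.

\subsection{The problem and the main results}
We consider the following case of the limit multiplicity problem.

\begin{prob}\label{prob}
For a cohomological representation $\pi$ of $\Sp_{2g}(\R)$, find the order of growth of $m(\pi, Mp^\ell)$ as $\ell \to \infty$.
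\end{prob}

The closest earlier results are the following.
\begin{itemize}
\item
For discrete series, the answer is given by Savin \cite{Sa}.
\item
Cossutta \cite{Co} and Cossutta--Marshall \cite{CoM} estimated the contribution of theta lifts. This settles certain representations of small cohomological degree.
\item
For $\SO_5$, which is isogenous to $\Sp_4$, Evra--Gerbelli-Gauthier--Gustafsson \cite{EGG} proved upper bounds up to an $\epsilon$ in the exponent, for all levels without small prime factors.
\item
For unitary groups, upper bounds were obtained by Marshall--Shin \cite{MS}, Gerbelli-Gauthier \cite{G} and Dalal--Gerbelli-Gauthier \cite{DG}.
The last paper also gives asymptotics for a class of representations, and conjectures the optimal exponent in general.
\end{itemize}
The number $E(\pi)$ is the symplectic counterpart of the exponent conjectured in \cite{DG}.
The arguments of \cite{MS,DG} use places where the group becomes $\GL_N$, and the absence of such places for symplectic groups is singled out in \cite{DG} as an obstacle.

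\begin{thm}\label{main}
Let $g \geq 1$, let $\pi$ be a cohomological representation of $\Sp_{2g}(\R)$, and let $p$ be an odd prime.
\begin{enumerate}
\item
For every $M$ prime to $p$, we have $m(\pi, Mp^\ell) \ll p^{\ell E(\pi)}$.
\item
If $p \geq 5$, there is an integer $M_0$ prime to $p$ such that, for every multiple $M$ of $M_0$ prime to $p$,
\[
m(\pi, Mp^\ell) \asymp p^{\ell E(\pi)} \quad \text{as } \ell \to \infty.
\]
\end{enumerate}
The implied constants depend on $\pi$, $p$ and $M$.
\end{thm}

Matsushima's formula for $L^2$-cohomology \cite{BC} gives the following consequence.
Let $Y(M)$ be the quotient of the Siegel upper half space by $\Gamma(M)$.

\begin{cor}\label{betti}
Let $p \geq 5$, and let $M$ be prime to $p$ and sufficiently divisible.
Let $E_k$ be the largest value of $E(\pi)$ among the $\pi$ which have cohomology in degree $k$ with trivial coefficients, assuming that such $\pi$ exist.
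Then
\[
\dim H^k_{(2)}(Y(Mp^\ell),\C) \asymp p^{\ell E_k}.
\]
\end{cor}

The same holds for any algebraic coefficient system.
For example, $(E_2,E_3) = (5,10)$ if $g=2$, and $(E_3,E_4,E_5,E_6) = (6,9,12,21)$ if $g=3$.

Our local result is as follows.

\begin{thm}\label{local}
Suppose that $p$ is odd.
There is a constant $C>0$ such that, for every $A$-parameter $\psi$ for $H(F)$ and every $\ell \geq 1$:
\begin{enumerate}
\item
$n(\psi,K_\ell) \leq C q^{\ell\delta(\psi)}$;
\item
$n(\psi,K_\ell) = 0$ if $\ell \leq \lev(\psi)-C$;
\item
$n(\psi,K_\ell) \geq C^{-1}q^{\ell\nu(H)}$ if $\psi$ is tempered and $\ell \geq \lev(\psi)+C$.
\end{enumerate}
\end{thm}

The point is that $C$ does not depend on $\psi$.
For $\GL_N$, a bound like (1), with an $\epsilon$ in the exponent, is due to Dalal--Gerbelli-Gauthier--Marshall \cite{DGM}.
Their proof uses degenerate Whittaker models and the mirabolic subgroup.

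\begin{rem}
Our constants depend on $p$, so we obtain nothing for levels with unbounded prime factors. We do not treat $p=2$.
We use Arthur's classification \cite{Ar} throughout. The statements on which it was conditional are established in \cite{AGIKMS} and \cite{HD}.
\end{rem}

\subsection{Outline of the proof}
The idea we take from \cite{AC} is this.
The sum of the characters in $\Pi_\psi$ \emph{without signs} is a transfer from the endoscopic group attached to $s_\psi = \psi(1,1,-1)$.
The stable characters of that group are in turn given by twisted characters of general linear groups.
Both transfers commute with dilations near the identity, so the growth of $\Pi_\psi$ can be read off on twisted $\GL_N$.
This comparison goes back to Konno \cite{K} and Varma \cite{V} in the generic case; see also \cite{LS}.
The identity attached to $s_\psi$ was used for counting in \cite{MS,G}.
We follow the method of \cite{AC} but use none of its theorems.

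The first step is a uniform substitute for the twisted local character expansion (Theorem \ref{twist}).
Bounding a twisted trace by a dimension would roughly double the exponent, so we argue differently.
By the orbit method and Glauberman's correspondence, the Fourier transform of the twisted character is supported on the $K$-types of the underlying representation.
We show that these $K$-types have bounded multiplicity near semisimple elements (Proposition \ref{mult}), by adapting Bernstein's proof of uniform admissibility \cite{Be}.
We then pass from this bound to all larger scales by alternating homogeneity and semisimple descent (Proposition \ref{growth}).
Descent of this kind originates with Howe and Harish-Chandra \cite{HC}; for its use in the tame case, see Kim--Murnaghan \cite{KM}.

The second step transfers this estimate to $H$ and proves Theorem \ref{local} (Section \ref{sec.standard}).

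The third step is global (Section \ref{sec.global}).
About $p^{\ell\sum_d\beta_d}$ global parameters of a given shape occur at level $Mp^\ell$.
Each contributes $O(p^{\ell\delta(\psi)})$, and sufficiently many attain this size.
The two propositions are proved last, in Section \ref{sec.props}.

\begin{rem}\label{OvsSO}
For $H=\SO_{2n}$, Arthur's packets consist of $\mathrm{O}_{2n}$-orbits of representations.
We therefore take $K$ and the test functions to be invariant under an outer automorphism; the groups $K_\ell$ have this property.
In global counts this changes only bounded factors.
\end{rem}

\section{Twisted characters}
In this section $p$ is odd, $G = \GL_N(F)$ and $\g = \mathfrak{gl}_N(F)$.

\subsection{A uniform estimate}
Fix a nondegenerate form on $F^N$, alternating if $N$ is even and symmetric if $N$ is odd.
Let $X^\dagger$ denote the adjoint, and put $\theta(g) = (g^\dagger)^{-1}$ on $G$ and $\theta(X) = -X^\dagger$ on $\g$.
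Thus $\g^\theta$ is symplectic or odd orthogonal.

Let $\pi$ be an irreducible self-dual representation of $G$, and let $\tl\pi$ be an extension to $G \rtimes \langle\theta\rangle$.
Its character $\Theta_{\tl\pi}$ on $G\theta$ is locally integrable \cite{C}.
By \cite[II.2]{MW}, the local character expansion of $\pi$ has a unique maximal orbit.
We call its Jordan type the \emph{wavefront partition} of $\pi$.
For $\pi_\psi$, it is the transpose $\dd(\psi)^t$.

Put $\mathsf{Z} = \{\varpi^{-2k} \mid k \geq 0\}$.
For $\varphi \in C_c^\infty(\g^\theta)$ and large $z \in \mathsf{Z}$, set
\[
I_\theta(\tl\pi,\varphi,z) = \int_{\g^\theta} \Theta_{\tl\pi}(\exp(Y/z)\theta)\,\varphi(Y)\,dY.
\]

\begin{thm}\label{twist}
Let $\lambda$ be the Jordan type of a nilpotent orbit of dimension $2d$ in $\g^\theta \otimes \overline{F}$, and let $\varphi \in C_c^\infty(\g^\theta)$.
There is a constant $C$ such that, for every $\tl\pi$ with wavefront partition $\lambda$ and for $|z| \geq C$:
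\begin{enumerate}
\item $|I_\theta(\tl\pi,\varphi,z)| \leq C|z|^d$;
\item $I_\theta(\tl\pi,\varphi,z) = 0$ if $|z| \leq C^{-1}q^{\lev(\pi)}$;
\item in the range $|z| \geq Cq^{\lev(\pi)}$, $I_\theta(\tl\pi,\varphi,z)$ is a polynomial in $|z|$ of degree at most $\nu(\g^\theta)$.
\end{enumerate}
\end{thm}

\subsection{The orbit method}
Fix a norm on $\g$ and an additive character $\ee$ of $F$ with conductor $\OO$.
Fourier transforms and dual lattices $\Lambda^\perp$ refer to the pairing $\ee(\tr XY)$.
Choose a $\theta$-stable lattice $L \subset \g$ with $L \cdot L \subset p^2L$, and put $K = \exp L = 1+L$.
By Howe \cite{Ho}, the irreducible representations $\rho_\Omega$ of $K$ correspond to the $K$-orbits $\Omega \subset \g/L^\perp$, and
\begin{equation}\label{kirillov}
\tr\rho_\Omega(\exp Y) = |\Omega|^{-1/2}\sum_{X \in \Omega}\ee(\tr XY).
\end{equation}
The same holds for $K^\theta = \exp L^\theta$ and the orbits in $\g^\theta/B$, where $B = L^\perp \cap \g^\theta$.

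Let $m_\Omega(\pi)$ be the multiplicity of $\rho_\Omega$ in $\pi$.
Let $\Sc(\pi) \subset \g$ be the union of the cosets belonging to orbits $\Omega$ with $m_\Omega(\pi)>0$.
This set is $\theta$-stable.

Let $\mathcal U \supset L$ be the set of $Y \in \g$ whose eigenvalues have absolute value at most $|p|^2$.
Let $T_{\tl\pi}$ be the Fourier transform of the function $\1_{\mathcal U}(Y)\Theta_{\tl\pi}(\exp(Y)\theta)$ on $\g^\theta$.
It is a $G^\theta$-invariant distribution.
We normalize it so that $T_{\tl\pi}(\1_{X+B})$ is the average of $\Theta_{\tl\pi}(\exp(Y)\theta)\ee(-\tr XY)$ over $Y \in L^\theta$.

\begin{lem}\label{types}
The following hold.
\begin{enumerate}
\item
For $g$ in a fixed compact subset of $G$, the set $\Ad(g)\Sc(\pi)$ lies within a distance of $\Sc(\pi)$ that is bounded independently of $\pi$.
\item
Any two cosets of $L^\perp$ in $\Sc(\pi)$ contain $G$-conjugate elements.
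\item
$\Sc(\pi)$ lies within a bounded distance, depending on $\pi$, of the closure of the wavefront orbit of $\pi$.
Moreover $1+\min_{X \in \Sc(\pi)}|X| \asymp q^{\lev(\pi)}$, uniformly in $\pi$.
\item
If $X \in \g^\theta$ and $\Omega$ is the orbit of $X+L^\perp$, then
$|T_{\tl\pi}(\1_{X+B})| \leq m_\Omega(\pi)\,|\Omega^\theta|^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T_\pi$ be the analogous $G$-invariant distribution on $\g$ defined by $\Theta_\pi$.
By \eqref{kirillov}, we have $T_\pi(\1_{X+L^\perp}) = m_\Omega(\pi)|\Omega|^{-1/2} \geq 0$.
Choose a lattice $B'$ containing $L^\perp$ and $\Ad(g)L^\perp$ for all $g$ in the compact set.
For $X \in \Sc(\pi)$, invariance and positivity give
\[
T_\pi(\1_{\Ad(g)X+B'}) \geq T_\pi(\1_{\Ad(g)(X+L^\perp)}) > 0.
\]
Hence $\Ad(g)X+B'$ meets $\Sc(\pi)$, which is (1).

Suppose that $\rho_\Omega$ and $\rho_{\Omega'}$ occur in $\pi$.
As $\pi$ is irreducible, there is $g$ such that $\rho_\Omega$ and the $g$-conjugate of $\rho_{\Omega'}$ have a common constituent on $K \cap gKg^{-1} = \exp(L \cap \Ad(g)L)$.
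Computing the inner product of their characters by \eqref{kirillov}, we find $X \in \Omega$ and $X' \in \Omega'$ with $X-\Ad(g)X' \in L^\perp+\Ad(g)L^\perp$.
This gives (2).

If $X \in \Sc(\pi)$, then $T_\pi(\1_{X+B'})>0$ for every lattice $B' \supset L^\perp$.
For $B'$ large, this value is computed by the local character expansion, which proves the first part of (3).
The second part holds because, for $\ell$ larger than a constant, $\pi$ has vectors fixed by $1+\varpi^\ell M_N(\OO)$ exactly when $\Sc(\pi)$ meets $\varpi^{-\ell}M_N(\OO)$.

Only the $\theta$-stable $\rho_\Omega$ contribute to $\Theta_{\tl\pi}$ on $K\theta$.
Such a representation contributes $\tl m_\Omega \tr\tl\rho_\Omega$, where $\tl\rho_\Omega$ is an extension and $|\tl m_\Omega| \leq m_\Omega(\pi)$.
Since $K$ is pro-$p$ with $p$ odd, Glauberman's results \cite[Chapter 13]{I} apply.
They say that $\Omega^\theta$ is a single $K^\theta$-orbit.
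They also say that, up to sign, $k \mapsto \tr\tl\rho_\Omega(k\theta)$ is the character of the unique irreducible representation of $K^\theta$ occurring in $\rho_\Omega$ with odd multiplicity.
By \eqref{kirillov}, the representation attached to an orbit $\Omega' \subset \g^\theta/B$ occurs with multiplicity
\[
|\Omega|^{-1/2}\,|\Omega'|^{-1/2}\;\#\{X \in \Omega \mid \tfrac12(X+\theta X) \in \Omega'\}.
\]
The first two factors are powers of $p$, and $\theta$ acts on the last set.
So the multiplicity is odd exactly when $\Omega' = \Omega^\theta$.
Now (4) follows from \eqref{kirillov} for $K^\theta$.
\end{proof}

\subsection{Two propositions on sequences}\label{sec.seq}
We prove uniformity by contradiction, and so we work with sequences indexed by $n$, usually omitting the index.
Fix a free ultrafilter on the positive integers.
Limits and the symbols $O$, $o$, $\asymp$ are taken along it, and assertions about sequences are meant for almost all $n$.
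Thus a bounded sequence in $\g$ converges, and a sequence in a finite set is constant.
We need one diagonal argument:
\begin{itemize}
\item[$(*)$]
if a statement $P(n,t)$ holds at $t=t_n$ for every sequence $t_n \to \infty$, then there is a constant $t_0$ such that, for almost all $n$, it holds for all $t \geq t_0$.
\end{itemize}
Indeed, otherwise one can choose failures $t_n$ tending to infinity.

\begin{prop}\label{mult}
Let $\pi$ be a sequence of irreducible representations of $G$.
Let $\Gamma$ be a sequence in a fixed Cartan subalgebra of $\g$, let $X = \Gamma+O(1)$, and let $\Omega$ be the orbit of $X+L^\perp$.
Then $m_\Omega(\pi) = O(1)$.
\end{prop}

The second proposition is proved by descent, so we state it for a class of subalgebras.
Let $\fa \subset \g$ be $\theta$-stable and equal to the centralizer of a commutative semisimple subalgebra, and put $A = \fa^\times$.
Then $\fa \otimes \overline F = \bigoplus_j \mathfrak{gl}(V_j)$, where $\overline F^N = \bigoplus_j V_j$.
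For $X \in \fa$, let $\chi_\fa(X)$ be the tuple of its characteristic polynomials on the $V_j$.
Let $\lambda_\fa(X)$ be the componentwise sum of the Jordan types of $X|_{V_j}$, over all $j$ and all eigenvalues.
The $k$-th partial sum of $\lambda_\fa(X)$ is the sum over $j$ of the largest dimension of an $X$-stable subspace of $V_j$ generated by $k$ vectors.
Hence, for a fixed partition $\lambda$ of $N$, the set
\[
\ZZ_\fa = \{X \in \fa \mid \lambda_\fa(X) \leq \lambda\}
\]
is Zariski closed.
It is stable under $\Ad(A)$, under scalars, and under translation by the center of $\fa$.
Put
\[
d(\fa) = \max\{\tfrac12\dim \Ad(A^\theta)X \mid X \in \ZZ_\fa \cap \fa^\theta\}.
\]
For $\Gamma$ in a Cartan subalgebra of $\fa^\theta$, put $D_\fa(\Gamma) = \prod_\alpha \max(1,|\alpha(\Gamma)|)$, where $\alpha$ runs over all roots of $\fa^\theta$.

A \emph{scale} is a sequence $z$ in $\mathsf Z$ with $|z| \to \infty$.
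Consider a sequence $T$ of $A^\theta$-invariant distributions on $\fa^\theta$, a sequence $\Sc$ of $\theta$-stable subsets of $\fa$, a sequence $c$ of positive numbers, and a scale $w$.
We write $T^z(f) = T(f(\cdot/z))$.
We write $X \in \Sc+O(\rho)$ if the distance from $X$ to $\Sc$ is $O(\rho)$.
For a scale $z$, let $\LL(z) \subset \fa$ be the closed set of all limits of $X/z$ with $X \in \Sc$ and $X=O(z)$.
We call $(T,\Sc,c,w)$ a \emph{system on $\fa$} if the following hold for some fixed lattice $B \subset \fa^\theta$.
\begin{description}
\item[(S1)]
If $X \in \Sc$ is $O(w)$ and $g$ stays in a compact subset of $A$, then $\Ad(g)X \in \Sc+O(1)$.
\item[(S2)]
If $X,X' \in \Sc$ are $O(w)$, there are $Y = X+O(1)$ and $Y' = X'+O(1)$ in $\fa$ with $\chi_\fa(Y) = \chi_\fa(Y')$.
\item[(S3)]
$0 \in \LL(w) \subset \ZZ_\fa$.
\item[(S4)]
If $X \in \fa^\theta$ and a scale $\rho$ are $O(w)$, and $T(\1_{X+\rho B}) \neq 0$, then $X \in \Sc+O(\rho)$.
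\item[(S5)]
If $\Gamma = o(w)$ lies in a fixed Cartan subalgebra of $\fa^\theta$, and $X = \Gamma+O(1)$ lies in $\fa^\theta$, then $T(\1_{X+B}) = O(c\,D_\fa(\Gamma)^{-1/2})$.
\end{description}

\begin{prop}\label{growth}
Let $(T,\Sc,c,w)$ be a system on $\fa$, let $z=O(w)$ be a scale, and let $f \in C_c^\infty(\fa^\theta)$.
\begin{enumerate}
\item $T^z(f) = O(c\,|z|^{d(\fa)})$.
\item If $0 \in \LL(z)$ and all nilpotent orbital integrals of $f$ vanish, then $T^z(f)=0$.
\end{enumerate}
\end{prop}

Both propositions will be proved in Section \ref{sec.props}.

\subsection{Proof of Theorem \ref{twist}}
There is $f \in C_c^\infty(\g^\theta)$, a Fourier transform of $\varphi$, such that $I_\theta(\tl\pi,\varphi,z) = T_{\tl\pi}^z(f)$ for all $\tl\pi$ and $|z| \geq C$.
Part (2) follows from Lemma \ref{types} (3) and (4).

Let $\tl\pi$ be any sequence with wavefront partition $\lambda$, and let $z$ be any scale.
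We claim that $(T_{\tl\pi},\Sc(\pi),1,w)$ is a system on $\g$ with $z=O(w)$, if $w$ grows fast enough.
Conditions (S1)--(S4) follow from the four parts of Lemma \ref{types}.
Let $X = \Gamma+O(1)$ be as in (S5).
The stabilizer of $X+B$ in $K^\theta$ consists of the $\exp Y$ with $[Y,X] \in B$.
Therefore
\[
|\Omega^\theta| = |(B+[X,L^\theta])/B| \asymp |(B+[\Gamma,L^\theta])/B| \asymp D_\g(\Gamma).
\]
A Cartan subalgebra of $\g^\theta$ lies in one of $\g$, so (S5) follows from Lemma \ref{types} (4) and Proposition \ref{mult}.

Next, $d(\g) \leq d$.
Indeed, let $X \in \ZZ_\g \cap \g^\theta$.
Over $\overline F$, the closure of the cone generated by the orbit of $X$ contains a nilpotent orbit of the same dimension as that of $X$ \cite{BK}.
This nilpotent orbit lies in $\ZZ_\g$, so its Jordan type is at most $\lambda$, and its dimension is at most $2d$.
Thus $T^z_{\tl\pi}(f) = O(|z|^d)$ for all sequences $\tl\pi$ and scales $z$, which proves (1).

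Put $(\tau f)(X) = f(\varpi^2X)$.
Then $T^z(\tau f) = T^{\varpi^{-2}z}(f)$, and the nilpotent orbital integrals satisfy
\begin{equation}\label{homog}
\mu_\oo(\tau f) = q^{\dim\oo}\mu_\oo(f).
\end{equation}
So they all vanish on $f' = \prod_{j=0}^{\nu(\g^\theta)}(\tau-q^{2j})f$.
By Proposition \ref{growth} (2), $T_{\tl\pi}^z(f') = 0$ whenever $q^{\lev(\pi)} = o(z)$.
Hence there is a constant $C$ such that $T_{\tl\pi}^z(f')=0$ for all $\tl\pi$ and all $|z| \geq Cq^{\lev(\pi)}$.
This is a linear recurrence for $T^z_{\tl\pi}(f)$, whose solutions are the polynomials in (3).
\qed

\section{Standard endoscopy}\label{sec.standard}
In this section we return to the classical group $H$ and prove Theorem \ref{local}.

\subsection{Transfer and dilation}
Write $\psi = \psi_+ \oplus \psi_-$ according to the eigenvalues $\pm1$ of $s_\psi$, and put $N_\pm = \dim\psi_\pm$.
The partitions $\dd_+ = \dd(\psi_+)$ and $\dd_- = \dd(\psi_-)$ consist of the odd and the even parts of $\dd(\psi)$, respectively.
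The decomposition determines an endoscopic group $H_+ \times H_-$ of $H$, and $\psi_\pm$ is an $A$-parameter for $H_\pm$.
Only finitely many endoscopic data arise in this way.
If $N_\pm = 0$, the corresponding factor is omitted.
We use the following statements from \cite[Theorem 2.2.1, Corollary 2.1.2]{Ar}, which hold for all $p$.
Here $S\Theta_{\psi_\pm}$ is Arthur's stable distribution, and Remark \ref{OvsSO} is in force.
\begin{description}
\item[(T1)]
If $f'$ is a transfer of $f \in C_c^\infty(H(F))$ to $H_+ \times H_-$, then
\[
\sum_{\pi \in \Pi_\psi}\Theta_\pi(f) = (S\Theta_{\psi_+} \otimes S\Theta_{\psi_-})(f').
\]
\item[(T2)]
Every test function $f_\pm$ on $H_\pm(F)$ is a transfer of a test function $\tl f_\pm$ on twisted $\GL_{N_\pm}(F)$, and then $S\Theta_{\psi_\pm}(f_\pm) = \Theta_{\tl\pi_{\psi_\pm}}(\tl f_\pm)$.
\end{description}
(If $H_+$ is the split torus $\SO_2$, then (T2) follows by taking constant terms.)

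Let $\nu_\pm = \lfloor N_\pm/2 \rfloor^2$. This is the value of $\nu(\g^\theta)$ for $\GL_{N_\pm}$.

\begin{lem}\label{transfer}
Fix the endoscopic datum.
There are finitely many involutions $\theta_{\pm,j}$ of $\GL_{N_\pm}(F)$, as in Theorem \ref{twist}, and test functions $\varphi_{\pm,j}$, such that
\[
|z|^{-\nu(H)}\,n(\psi,K_\ell) = \sum_j \prod_{\pm} |z|^{-\nu_\pm}\, I_{\theta_{\pm,j}}(\tl\pi_{\psi_\pm},\varphi_{\pm,j},z)
\]
for all $\psi$ giving this datum, all even $\ell$ larger than a constant, and $z = \varpi^{-\ell}$.
\end{lem}
\begin{proof}
For a test function $\varphi$ on a reductive Lie algebra $\mathfrak k$, put $\varphi_z(Y) = |z|^{\dim\mathfrak k-\nu(\mathfrak k)}\varphi(zY)$.
The orbital integrals $J_Y$, normalized by the square root of the Weyl discriminant, satisfy
\begin{equation}\label{dil}
J_Y(\varphi_z) = |z|^{\mathrm{rank}\,\mathfrak k}J_{zY}(\varphi).
\end{equation}
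For large $z$, we view $\varphi_z$ as a function on the group by the exponential map.
When $\mathfrak k = \g^\theta$, we view it as a function on $G\theta$ by Harish-Chandra's descent at $\theta$.
Then $\Theta_{\tl\pi}(\varphi_z) = |z|^{-\nu(\g^\theta)}I_\theta(\tl\pi,\varphi,z)$.
If $\varphi$ is the normalized characteristic function of the integral matrices in $\h(F)$, then $\Theta_\pi(\varphi_z) = |z|^{-\nu(H)}\dim\pi^{K_\ell}$.

Take this $\varphi$, and fix a large $z_0$.
Transfer $\varphi_{z_0}$ to $H_+ \times H_-$, write the result as a sum of products, and lift each factor by (T2).
The correspondences of conjugacy classes are given by matching eigenvalues.
So, after multiplying by characteristic functions of invariant open and closed sets, we may assume that all these functions are supported in small invariant neighborhoods of $1$, or of the semisimple twisted classes with norm $1$.
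The latter are the classes of the involutions given by alternating forms ($N_\pm$ even) or symmetric forms ($N_\pm$ odd), and are finite in number.
By descent, we may thus replace the lifted functions by finite sums of functions $(\varphi_{\pm,j})_{z_0}$.

Near these points, the correspondence of classes commutes with dilations in exponential coordinates.
The transfer factors without $\Delta_{IV}$ are constant multiples of Lie algebra transfer factors there, and are therefore invariant under dilation by squares.
See \cite[Section 2]{W97} and \cite[Section 3]{Fe} for the standard case, and \cite[Section 3.9]{W08} for the twisted case.
All the Lie algebras involved have the same total rank.
Hence \eqref{dil} shows that the functions still match when $z_0$ is replaced by any $z \in \mathsf Z$ with $|z| \geq |z_0|$.
Now apply (T1) and (T2).
\end{proof}

\begin{lem}\label{part}
The partition $\dd_\pm^t$ is symplectic if $N_\pm$ is even, and orthogonal if $N_\pm$ is odd.
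The corresponding nilpotent orbit has dimension $2(\nu_\pm - b(\dd_\pm))$.
Moreover, $b(\dd(\psi)) = b(\dd_+)+b(\dd_-)$.
\end{lem}
\begin{proof}
Let $\dd = (d_1,d_2,\dots)$ be $\dd_+$ or $\dd_-$, of size $N'$.
Its nonzero parts have the same parity, and $k$ occurs $d_k-d_{k+1}$ times in $\dd^t$.
This number is even for $k \not\equiv N' \bmod 2$, which gives the first assertion.
The number of odd parts of $\dd^t$ is $\alt(\dd)$.
So the centralizer has dimension $\frac12(\sum_i d_i^2+(-1)^{N'}\alt(\dd))$ by \cite[Corollary 6.1.4]{CM}, which gives the second.
Finally, in one of $\dd_\pm$ every part has even multiplicity, and deleting two equal parts does not change $\alt$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Since $n(\psi,K_\ell)$ increases with $\ell$, we may assume that $\ell$ is even and large.
By Theorem \ref{twist} (1) and Lemma \ref{part}, the factor indexed by $\pm$ in Lemma \ref{transfer} is $O(|z|^{-b(\dd_\pm)})$, uniformly in $\psi$.
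This proves (1).
Part (2) follows from Theorem \ref{twist} (2), because $\lev(\psi)$ is the larger of $\lev(\psi_+)$ and $\lev(\psi_-)$.

Let $\psi$ be tempered, so that $\psi=\psi_+$ and $\delta(\psi) = \nu(H) =: \nu$.
By Theorem \ref{twist} (3), there is $t_0 \asymp q^{\lev(\psi)}$ such that $n(\psi,K_\ell) = \sum_j a_jt^j$ for $t = q^\ell \geq t_0$.
Here $j$ runs over a fixed finite set of integers, and $j \leq \nu$.
Interpolating at $t_0,q^2t_0,q^4t_0,\dots$ and using (1), we get $a_j = O(t_0^{\nu-j})$.
Hence
\[
n(\psi,K_\ell) \geq a_\nu t^\nu - O(t_0t^{\nu-1}).
\]
Letting $\ell \to \infty$, we see that $a_\nu$ is a linear combination, with fixed positive coefficients, of the numbers $\sum_{\pi \in \Pi_\psi}c_\oo(\pi)$ for the regular nilpotent orbits $\oo$.
Each $c_\oo(\pi)$ is the dimension of a space of Whittaker functionals \cite{MW}, and $\Pi_\psi$ has a generic member \cite[Proposition 8.3.2]{Ar}.
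So $a_\nu$ is bounded below independently of $\psi$, and (3) follows.
\qed

\section{Counting automorphic forms}\label{sec.global}
In this section we prove Theorem \ref{main}.

\subsection{Preliminaries}
Let $H$ be a quasi-split classical group over $\Q$.
A discrete global parameter for $H$ is a formal sum $\psi = \boxplus_i \tau_i \boxtimes S_{d_i}$ of distinct terms, where $\tau_i$ is a self-dual cuspidal representation of $\GL_{n_i}(\A)$.
Each term must have the type (orthogonal or symplectic) of $H^\vee$, and $\prod_i\omega_{\tau_i}^{d_i}$ must be the quadratic character which splits $H$.
We call $\psi$ \emph{generic} if all $d_i=1$.
By \cite[Theorem 1.5.2]{Ar}, the discrete spectrum is the sum, over all $\psi$, of the members $\otimes_v\pi_v$ of $\otimes_v\Pi_{\psi_v}$ for which $\prod_v\langle\cdot,\pi_v\rangle$ equals a certain character $\varepsilon_\psi$ of the component group of $\psi$.
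The multiplicities are one, or at most two for even orthogonal groups.
We record four local facts.
\begin{description}
\item[(L1)]
A localization $\psi_v$ may be unbounded. Its packet is then parabolically induced from an unramified twist of a packet with bounded parameter.
The twist does not affect dimensions of fixed vectors or levels, so Theorem \ref{local} still applies.
\item[(L2)]
If $K_v$ is hyperspecial, then $n(\psi_v,K_v)$ is $1$ when $\psi_v$ is unramified and $0$ otherwise.
For split groups, see \cite[Lemma 4.1.1]{T}; for the other groups we need only generic $\psi$, where this is the unramified Langlands correspondence.
\item[(L3)]
Fix a prime $v$, possibly $2$, and a subgroup $K_v$.
Then $n(\psi_v,K_v)$ is bounded, and vanishes unless $\lev(\psi_v)$ is bounded.
This follows by applying (T1) and (T2) to $\1_{K_v}$ and using uniform admissibility \cite{Be}.
Conversely, the packets of bounded level meet only finitely many Bernstein components, so all their members have vectors fixed by one subgroup $K_v$.
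\item[(L4)]
Each $\tau_{i,\infty}$ is generic and unitary, so its exponents lie in $(-\frac12,\frac12)$.
If the infinitesimal character of $\psi_\infty$ has entries in $\frac12\Z$, it follows that $\tau_{i,\infty}$ is tempered.
\end{description}

To a self-dual cuspidal $\tau$ on $\GL_n$ we attach a quasi-split group $H_\tau$.
It is $\SO_{n+1}$ if $\tau$ is symplectic, a form of $\SO_n$ if $\tau$ is orthogonal with $n$ even, and $\Sp_{n-1}$ if $n$ is odd.
In the last case we first twist $\tau$ by $\omega_\tau$.
Then $\tau$ is a generic parameter for $H_\tau$.
The Borel subgroups of $\SO_{2m+1}$, $\Sp_{2m}$ and $\SO_{2m}$ have dimensions $m(m+1)$, $m(m+1)$ and $m^2$.

\subsection{The upper bound}
\begin{lem}\label{upcount}
Let $p$ be odd.
Consider the self-dual cuspidal $\tau$ on $\GL_n$ of a given type which are unramified outside $Mp$, have bounded level at the primes dividing $M$, and satisfy $\lev(\tau_p) \leq \ell$.
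Require that $\tau_\infty$ has a fixed parameter, which is a sum of distinct two-dimensional irreducible representations of the given type and at most one character.
The number of such $\tau$ is $O(p^{\ell\beta})$, where $\beta$ is the dimension of a Borel subgroup of $H_\tau$.
\end{lem}
\begin{proof}
There are finitely many possible $\omega_\tau$, so we may fix it and the group $H = H_\tau$.
If $H$ is a torus, we are counting characters of a one-dimensional anisotropic torus, and the claim is clear.
Assume that $H$ is semisimple.
The component group of $\tau$ is trivial, so its whole global packet occurs in the discrete spectrum.
Fix a member $\pi_\infty$ of the archimedean packet; it is a discrete series.
By (L2), (L3) and Theorem \ref{local} (3), there are a fixed $K^p$ and a constant $C$ such that each $\tau$ contributes $\gg p^{\ell\nu(H)}$ to the multiplicity of $\pi_\infty$ at level $K^pK_{\ell+C}$.

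Square-integrable automorphic forms which are tempered at infinity are cuspidal \cite{Wa}.
In a normal tower, the cuspidal multiplicity of a fixed representation is bounded by a constant times the volume \cite{Sa}.
So the total multiplicity is $O(p^{\ell\dim H})$.
It remains to note that $\dim H-\nu(H) = \beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
By strong approximation and Arthur's theorem,
\[
m(\pi,Mp^\ell) \leq \sum_{\psi \,:\, \pi \in \Pi_{\psi_\infty}}\ \prod_{v<\infty} n(\psi_v,K_v),
\]
where $\prod_v K_v$ is the principal congruence subgroup of level $Mp^\ell$.
By (L4), $\psi_\infty$ is one of finitely many parameters of the form \eqref{AJ}.
We fix it, and we also fix the $n_i$, $d_i$ and $\tau_{i,\infty}$, for which there are finitely many choices.

The partition $\dd(\psi_p)$ consists of $d_0$ and $2m_d$ copies of each $d$.
Hence $\alt(\dd(\psi_p)) = d_0$, and
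\begin{equation}\label{delta}
\delta(\psi_p) = g^2-\Bigl(\frac{d_0-1}{2}\Bigr)^2-\sum_d m_d\frac{d(d-1)}{2} = E(\psi_\infty)-\sum_d\beta_d.
\end{equation}
By (L2), (L3) and Theorem \ref{local} (1), each term of the sum is $O(p^{\ell\delta(\psi_p)})$.
By (L2), (L3) and Theorem \ref{local} (2), a term is nonzero only if every $\tau_i$ is as in Lemma \ref{upcount}, with $\ell+C$ in place of $\ell$.

The $\tau_i$ with $d_i=d$ are symplectic if $d$ is even and orthogonal if $d$ is odd.
Exactly one $n_i$ is odd, and for it $d_i=d_0$.
Also $\sum_{d_i=d}\lfloor n_i/2\rfloor = m_d$.
So the dimensions of the Borel subgroups of the $H_{\tau_i}$ with $d_i=d$ add up to at most $\beta_d$.
The number of nonzero terms is therefore $O(p^{\ell\sum_d\beta_d})$.
\end{proof}

\subsection{The lower bound}
Let $p \geq 5$.
Fix $\psi_\infty = \bigoplus_d\phi_d \boxtimes S_d$ with $\pi \in \Pi_{\psi_\infty}$ and $E(\psi_\infty) = E(\pi)$.
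Choose an imaginary quadratic field $k$ in which $p$ splits, with quadratic character $\omega$, and an odd prime $u$ which is inert in $k$.
For each $d$ with $\phi_d \neq 0$, put $m=m_d$ and
\[
H_d = \begin{cases}
\SO_{2m+1} & \text{if $d$ is even},\\
\Sp_{2m} & \text{if $d=d_0$},\\
\text{the quasi-split $\SO_{2m}$ attached to $\omega^m$} & \text{otherwise}.
\end{cases}
\]
This group is split at $p$, and its Borel subgroups have dimension $\beta_d$.
The representation $\phi_d$, twisted by its determinant if $d=d_0$, is a discrete series parameter for $H_d(\R)$.

We also fix a discrete parameter $\phi_{d,u}$ for $H_d(\Q_u)$ which is trivial on $\SL_2(\C)$.
Namely, we take the sum of $m$ distinct irreducible representations of the required type induced from characters of $k_u^\times$, and add $\omega_u^m$ if $d=d_0$.
The packet of $\phi_{d,u}$ consists of supercuspidal representations \cite{X}.

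\begin{lem}\label{lowcount}
For large $\ell$, there are $\gg p^{\ell\beta_d}$ generic discrete global parameters $\phi$ for $H_d$ such that:
\begin{itemize}
\item $\phi_\infty$ is the above parameter, and $\phi_u = \phi_{d,u}$;
\item $\phi_p = \bigoplus_{i=1}^m(\chi_i \oplus \chi_i^{-1})$, plus the trivial character if $d=d_0$, where the characters $\chi_i$ have level at most $\ell$;
\item $\phi$ has bounded level at the primes ramified in $k$, and is unramified at all remaining primes.
\end{itemize}
\end{lem}
\begin{proof}
Write $H=H_d$; we may assume that $m \geq 1$.
Let $\mathbb T \cong \GL_1^m$ be a split maximal torus over $\Q_p$, with Weyl group $W$.
Let $\mathcal X$ be the set of characters $\chi = (\chi_1,\dots,\chi_m)$ of $\mathbb T(\Z_p)$ of conductor at most $\ell$ such that all $\chi_i^2$ and all $\chi_i\chi_j^{\pm1}$ ($i \neq j$) have conductor at least $\ell-c$.
For a large constant $c$, we have $|\mathcal X| \gg p^{\ell m}$.

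Let $c_\alpha$ be the conductor of $\chi \circ \alpha^\vee$.
Let $J_\chi$ be the group generated by $\mathbb T(\Z_p)$ and the root subgroups of level $\lfloor c_\alpha/2\rfloor$ for $\alpha>0$ and $\lceil c_\alpha/2\rceil$ for $\alpha<0$.
Since $p \geq 5$, Roche \cite[Section 7]{R} shows that $\chi$ extends to a type on $J_\chi$ for the principal series component of $\chi$.
He also shows that the $(J_\chi,\chi)$-eigenspace of a representation is isomorphic to the $\chi$-eigenspace of its Jacquet module.
Let $h_p$ be the sum over $\chi \in \mathcal X$ of the corresponding idempotents.
Then
\[
h_p(1) \gg p^{\ell m}p^{\ell\nu(H)} = p^{\ell\beta_d},
\qquad
0 \leq \tr\pi_p(h_p) \leq |W|
\]
for every irreducible $\pi_p$.
If the trace is nonzero, then $\pi_p$ is a subquotient of a principal series induced from an extension of some $\chi \in \mathcal X$.
Such a principal series is irreducible, since $\chi$ is regular and all $\chi\circ\alpha^\vee$ are ramified.
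For any fixed $j$ and large $\ell$, the set $\mathcal X$ is stable under multiplication by characters of conductor at most $j$, and these do not change $J_\chi$.
So the support of $h_p$ shrinks to $\{1\}$ as $\ell \to \infty$.

Let $h_u$ be a matrix coefficient of a member of $\Pi_{\phi_{d,u}}$ with $h_u(1) \neq 0$.
At the other primes let $h_v$ be the characteristic function of a fixed open compact subgroup, hyperspecial if $v$ is unramified in $k$.
Put $h = \prod_v h_v$.
Let $\xi$ be a finite-dimensional representation of $H(\R)$ with the infinitesimal character of $\phi_d$.
Arthur's $L^2$-Lefschetz formula \cite[Theorem 6.1]{A89} expresses
\begin{equation}\label{lef}
\sum_{\sigma} m_{\mathrm{disc}}(\sigma)\,\mathrm{EP}(\sigma_\infty \otimes \xi^\vee)\,\tr\sigma_f(h),
\end{equation}
where $\mathrm{EP}$ is the Euler characteristic of relative Lie algebra cohomology, as a sum over Levi subgroups of orbital integrals of constant terms of $h$.
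As $h_u$ is cuspidal, only the $\R$-elliptic semisimple classes in $H(\Q)$ contribute.
Their eigenvalues have absolute value one and bounded denominators, so finitely many characteristic polynomials occur.
For large $\ell$, the support of $h_p$ excludes all of them except that of $1$.
Hence \eqref{lef} is a fixed nonzero multiple of $h_p(1)$.

Let $\phi$ be the parameter of a representation $\sigma$ contributing to \eqref{lef}.
Since $\sigma_u$ is supercuspidal, $\phi_u$ is bounded by (L1).
Two $A$-parameters whose packets meet have the same restriction to the diagonal $\SL_2(\C)$ \cite[Corollaire 4.2]{M}.
So $\phi_u = \phi_{d,u}$, and in particular $\phi$ is generic.
Then $\phi_p$ is the $L$-parameter of the principal series $\sigma_p$.
By (L4), $\phi_\infty$ is tempered, and so it is determined by its infinitesimal character.
The conditions at the other primes follow from (L2) and (L3).
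Finally, each $\phi$ contributes $O(1)$ to \eqref{lef}, so there are $\gg h_p(1)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
For each $d$, choose $\phi^{(d)}$ as in Lemma \ref{lowcount}, and twist $\phi^{(d_0)}$ by the power of $\omega$ which makes the determinant of
\[
\psi = \boxplus_d\ \phi^{(d)} \boxtimes S_d
\]
trivial.
We obtain $\gg p^{\ell\sum_d\beta_d}$ distinct discrete parameters for $\Sp_{2g}$, all with the chosen component $\psi_\infty$.
By (L2) and (L3), there is a fixed $M_0$, prime to $p$, with the following property.
At $v \mid M_0$ every member of $\Pi_{\psi_v}$ has vectors of level $M_0$, and at $v \nmid M_0p$ there is a spherical member.
We take $M_0$ divisible by $u$.

Since $\omega_p$ is trivial, $\psi_p$ factors through the Levi subgroup $\prod_d\GL_d^{m_d} \times \Sp_{d_0-1}$ of a parabolic subgroup $P$.
By \cite[Propositions 2.4.3, 7.4.1]{Ar}, $\Pi_{\psi_p}$ contains all constituents of a representation induced from a character of $P$ which is trivial on $P \cap K_\ell$.
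Therefore, by \eqref{delta},
\[
n(\psi_p,K_\ell) \geq |P(\Z/p^\ell) \backslash \Sp_{2g}(\Z/p^\ell)| \geq p^{\ell\delta(\psi_p)}.
\]
The component group of $\psi_p$ has bounded order.
So the members of $\Pi_{\psi_p}$ with some one character $\langle\cdot,\pi_p\rangle$ already have $\gg p^{\ell\delta(\psi_p)}$ fixed vectors.
Take these members at $p$, take $\pi$ at infinity, and take members with vectors of level $M_0$ at the primes other than $p$ and $u$.

It remains to satisfy the sign condition, which we do at $u$.
The parameter $\psi_u$ is multiplicity free, so the global component group injects into the local one.
Also $\psi_u$ is obtained from a discrete $L$-parameter by exchanging the two copies of $\SL_2(\C)$.
The Aubert involution matches the two packets, and changes their characters by a fixed character (\cite[Section 7.1]{Ar}, \cite[Section 4.4]{AGIKMS}).
Hence $\Pi_{\psi_u}$ realizes every character of the local component group, and we can choose $\pi_u$ so that the global character is $\varepsilon_\psi$.

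Thus each $\psi$ contributes $\gg p^{\ell\delta(\psi_p)}$ to $m(\pi,M_0p^\ell)$.
By \eqref{delta}, $m(\pi,M_0p^\ell) \gg p^{\ell E(\pi)}$.
The same bound holds for multiples of $M_0$, and part (1) completes the proof.
\end{proof}

\section{Proofs of the two propositions}\label{sec.props}
We use the conventions on sequences from Section \ref{sec.seq}.

\subsection{Proof of Proposition \ref{mult}}
The eigenvalues of $\Gamma$ fall into clusters, two of them being in the same cluster if their difference is $O(1)$.
Replace each eigenvalue by the average of its cluster.
This changes $\Gamma$ by $O(1)$ within the Cartan subalgebra.
So we may assume that each root $\alpha$ satisfies $\alpha(\Gamma)=0$ or $|\alpha(\Gamma)| \to \infty$.
The centralizer $\m \cong \prod_i M_{m_i}(E_i)$ of $\Gamma$ is then independent of $n$; put $M = \m^\times$.

Group the remaining roots by the $\asymp$-class of $\alpha(\Gamma)$.
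This gives a fixed orthogonal decomposition $\g = \m \oplus \q$, $\q = \bigoplus_j\q_j$, into $M$-stable subspaces.
Choose sequences $y_j$ in $F$ such that the eigenvalues of $\ad\Gamma$ on $\q_j$ are $\asymp y_j^2$.

Write $F^N = \bigoplus_a V_a$, where each $V_a$ is a line over one of the fields $E_i$, identified with that field.
Give $F^N$ the maximum norm.
Its stabilizer in $M$ is $K_M = \prod_i\GL_{m_i}(\OO_{E_i})$.
Let $S \subset M$ be the free abelian group of elements acting on each $V_a$ by a power of a fixed uniformizer.
Then $M = K_MSK_M$.
Let $\m^\circ$ and $\q_j^\circ$ be the unit balls for the operator norm.
They are $K_M$-stable, and they are the direct sums of their intersections with the spaces $\mathrm{Hom}_F(V_a,V_b)$.
On such a space, $t = (t_a) \in S$ multiplies the norm by $|t_b|/|t_a|$.

For constants $r$ and $s$, put
\[
\Lambda = \varpi^r\m^\circ \oplus \bigoplus_j \varpi^sy_j^{-1}\q_j^\circ,
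\qquad
\Lambda' = \varpi^r\m^\circ \oplus \{Z \in \q \mid [Z,\Gamma] \in \Lambda^\perp\}.
\]
Choose $s$ so large that $\tr(\Gamma[\Lambda,\Lambda]) \subset \OO$.
Then $\Lambda \subset \Lambda'$, and $\Lambda' \cap \q$ is $\bigoplus_j y_j^{-1}\q_j^\circ$ up to bounded factors.
By the ultrametric inequality, $[\q_i,\q_j]$ has components only in $\m$ and in those $\q_k$ with $y_k = O(\max(|y_i|,|y_j|))$.
Since every $|y_j| \to \infty$, for large $r$ we have
\begin{equation}\label{box}
[\Lambda',\Lambda'] \subset p^2\Lambda, \qquad \Lambda \subset L, \qquad X \in \Gamma+\Lambda^\perp.
\end{equation}
So $J = \exp\Lambda$ is a normal subgroup of bounded index in $J' = \exp\Lambda'$.
By the Campbell--Hausdorff formula, $\chi(\exp Y) = \ee(\tr\Gamma Y)$ is a character of $J$.
The group $K_MJ'$ normalizes $(J,\chi)$.
By \eqref{kirillov} and \eqref{box}, $\chi$ occurs in $\rho_\Omega$.
It therefore suffices to bound the dimension $\kappa$ of the $(J,\chi)$-eigenspace of $\pi$.
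Let $e$ be the idempotent of $(J,\chi)$.

We claim that $ege \neq 0$ implies $g \in J'MJ'$.
First, every element of $\Gamma+\Lambda^\perp$ is $J'$-conjugate into $\Gamma+(\Lambda^\perp \cap \m)$.
Indeed, if its $\q$-component $W$ lies in $p^i\Lambda^\perp$, choose $Z \in p^i\Lambda' \cap \q$ with $[Z,\Gamma] = -W$.
As $[\Lambda',\Lambda^\perp] \subset p^2\Lambda^\perp$, conjugation by $\exp Z$ moves the $\q$-component into $p^{i+1}\Lambda^\perp$, and this process converges.
Now if $ege \neq 0$, then $\chi$ agrees with its $g$-conjugate on $J \cap gJg^{-1}$.
Hence $\Gamma+\Lambda^\perp$ meets $\Ad(g)(\Gamma+\Lambda^\perp)$.
After multiplying $g$ on both sides by elements of $J'$, we get $\Ad(g)(\Gamma+Y) = \Gamma+Y'$ with $Y,Y' \in \m$ bounded.
The differences of distinct eigenvalues of $\Gamma$ tend to infinity.
So $g$ preserves each eigenspace of $\Gamma$, and $g \in M$ as claimed.

Fix an ordering of the lines $V_a$.
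Let $S^+ \subset S$ be the finitely generated monoid of those $t$ for which $|t_a|$ increases in this ordering.
The decomposition of $\Lambda$ into block upper triangular, diagonal and lower triangular parts gives $J = J^+J^0J^-$.
The character $\chi$ is trivial on $J^\pm$, and $S$ normalizes $(J^0,\chi)$.
For $t \in S^+$, we have $tJ^+t^{-1} \subset J^+$ and $t^{-1}J^-t \subset J^-$.
Consequently
\[
(ete)(et'e) = ett'e \qquad (t,t' \in S^+).
\]
So the $ete$ with $t \in S^+$ span a commutative algebra with a bounded number of generators.

By Burnside's theorem, the operators $ege$ span the endomorphism algebra of the eigenspace.
By the claim, they are multiples of the operators $x(ete)x'$, where $t$ lies in one of the monoids $S^+$, and $x,x'$ run over representatives of $K_MJ'/J$.
The number of these representatives is bounded.
A commutative algebra of $\kappa \times \kappa$ matrices with $l$ generators has dimension at most $\kappa^{2-2^{1-l}}$, by Kazhdan's lemma (see \cite{Be}).
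Hence $\kappa^2 = O(\kappa^{2-\epsilon})$ for a fixed $\epsilon>0$, and $\kappa = O(1)$.
\qed

\subsection{Preliminaries for Proposition \ref{growth}}
Let $(T,\Sc,c,w)$ be a system on $\fa$, and let $z=O(w)$ be a scale.
By (S1), $\LL(z)$ is $A$-invariant.

\begin{lem}\label{limit}
The following hold.
\begin{enumerate}
\item $\LL(z) \subset \ZZ_\fa$.
\item If the support of $f \in C_c^\infty(\fa^\theta)$ does not meet $\LL(z)$, then $T^z(f)=0$.
\item Suppose that $0 \in \LL(z)$.
Let $\NN'$ be the set of nilpotent elements of $\ZZ_\fa \cap \fa^\theta$.
For the orbits $\oo \subset \NN'$, choose test functions $f_\oo$ dual to the orbital integrals $\mu_\oo$.
Then for every $f \in C_c^\infty(\fa^\theta)$,
\begin{equation}\label{germ}
T^z(f) = \sum_{\oo \subset \NN'}\mu_\oo(f)\,T^z(f_\oo).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $X_0 \in \LL(z)$ is not in $\ZZ_\fa$.
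Choose an open compact set $U$, disjoint from $\ZZ_\fa$, which contains $X_0$ and a point of every nilpotent $A$-orbit outside $\ZZ_\fa$.
Put any $X \in \fa$ in rational canonical form and conjugate by diagonal matrices.
This gives $g_k \in A$ such that $\varpi^{2k}\Ad(g_k)X$ converges to a nilpotent element with the same value of $\lambda_\fa$.
Hence every $X \in U$ has a conjugate in $\varpi^{-2k}U$ for some $k \geq 1$.

Let $z'_n \in \mathsf Z$ be the largest element with $|z'_n| \leq \max(|z_n|,|w_n|)$ such that $\Sc_n$ meets $z'_nU$.
Then $|z'| \geq |z|$, and $\LL(z')$ meets $U$.
If $z' \asymp w$, this contradicts (S3).
If $z'=o(w)$, then by invariance $\LL(z')$ meets $\varpi^{-2k}U$ for some $k \geq 1$, contradicting the maximality of $z'$.
This proves (1).

For (2), choose a scale $\rho = o(z)$, write $f(\cdot/z)$ as a combination of characteristic functions of cosets of $\rho B$, and use (S4).

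If $0 \in \LL(z)$, then (S2) shows that $\LL(z)$ consists of nilpotent elements.
So $\LL(z) \cap \fa^\theta \subset \NN'$ by (1).
The $\mu_\oo$ form a basis of the invariant distributions supported on the closed set $\NN'$ \cite[Section 3]{HC}.
Dually, $f-\sum_\oo\mu_\oo(f)f_\oo$ is a sum of functions $h \circ \Ad(g)-h$ with $g \in A^\theta$, and a function supported off $\NN'$.
Now (3) follows from (2).
\end{proof}

Part (3) contains Proposition \ref{growth} (2).
The next lemma provides the inductive step for part (1).

\begin{lem}\label{descent}
Let $y=o(w)$ be a scale, and let $s \in \LL(y) \cap \fa^\theta$ be semisimple.
Let $\m$ be the centralizer of $s$ in $\fa$, and put $\q = [s,\fa]$ and $r = \dim\q^\theta$.
Then there is a system $(T_\m,\Sc_\m,c|y|^{r/2},y)$ on $\m$ with the following property.
If $X_0 \in \m^\theta$ is nilpotent and $f \in C_c^\infty(\fa^\theta)$ is supported near $s+X_0$, then $T^y(f) = T_\m^y(f')$ for some $f' \in C_c^\infty(\m^\theta)$.
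Moreover, $d(\m)+r/2 \leq d(\fa)$.
\end{lem}
\begin{proof}
Put $M=\m^\times$.
Let $\omega \subset \m$ be the set of elements whose eigenvalues are smaller in absolute value than all nonzero differences of eigenvalues of $s$.
It is open, closed, $M$-invariant and $\theta$-stable.
For $Y \in \omega$, the operator $\ad(s+Y)$ is invertible on $\q$, and $\lambda_\fa(s+Y) = \lambda_\m(Y)$.
Also $\chi_\fa(s+Y)$ determines $\chi_\m(Y)$.
For $Y \in \omega^\theta$, the $A^\theta$-orbit of $s+Y$ has dimension $r$ more than the $M^\theta$-orbit of $Y$.
This gives the last assertion.

The map
\begin{equation}\label{chart}
\q \times \m \to \fa, \qquad (Z,Y) \mapsto \Ad(\exp Z)(s+Y)
\end{equation}
is a local analytic isomorphism at $(0,Y)$ for each $Y \in \omega$, and so is its restriction to $\theta$-fixed points when $Y \in \omega^\theta$.
By Harish-Chandra's descent, $T^y$ gives a sequence of $M^\theta$-invariant distributions on $\omega^\theta$.
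We extend them by zero and call them $T_\m^y$; this defines $T_\m$.
If $f$ corresponds to $\alpha \otimes f'$ in the coordinates \eqref{chart}, then $T^y(f) = (\int\alpha)\,T_\m^y(f')$.
This proves the stated property.

Choose lattices $\q^\circ \subset \q^\theta$ and $B_\m \subset \m^\theta$ with $[\q^\circ,s] \oplus B_\m \supset B$.
Suppose that $Y \in \m^\theta$, that $Y/y \to Y_\infty \in \omega$, and that $\rho = o(y)$.
The chart maps a small product of balls near $(0,Y_\infty)$ onto a coset of its image under the differential.
So, with $\Lambda = [\q^\circ,s+Y_\infty] \oplus B_\m$,
\begin{equation}\label{ball}
T(\1_{ys+Y+\rho\Lambda}) = \mathrm{vol}(\q^\circ)\,|\rho/y|^r\,T_\m(\1_{Y+\rho B_\m}).
\end{equation}

Fix a $\theta$-stable open compact subgroup $K_A \subset A$, and define
\[
\Sc_\m = \{Y \in y\omega \mid \Ad(k)(ys+Y) \in \Sc \text{ for some } k \in K_A\}.
\]
Let $Y \in y\omega$ be $O(y)$, and let $1 \leq |\rho| = o(y)$.
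By the inverse function theorem, any element $ys+Y+O(\rho)$ of $\fa$ is $K_A$-conjugate to $ys+Y'$, with $Y' \in y\omega$ and $Y' = Y+O(\rho)$.
Together with (S1), this shows that
\begin{equation}\label{equiv}
ys+Y \in \Sc+O(\rho) \iff Y \in \Sc_\m+O(\rho).
\end{equation}

We now check the five conditions for $\m$.
Condition (S1) follows from \eqref{equiv}, as $M$ fixes $s$.
For (S2), apply (S2) in $\fa$, conjugate the two resulting elements into $ys+y\omega$ as above, and use that $\chi_\fa$ determines $\chi_\m$ there.

For (S3), write $\LL_\m$ for the limit sets of $\Sc_\m$.
Since $s \in \LL(y)$, \eqref{equiv} gives $0 \in \LL_\m(y)$.
If $Y \in \LL_\m(y)$, then $Y \in \omega$ and $s+Y \in \LL(y)$.
So $s+Y \in \ZZ_\fa$ by Lemma \ref{limit} (1), and $Y \in \ZZ_\m$.

Condition (S4) is trivial if $\rho \asymp y$.
If $\rho=o(y)$ and $T_\m(\1_{Y+\rho B_\m}) \neq 0$, then $Y/y$ has its limit in $\omega$.
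The conclusion then follows from \eqref{ball}, (S4) in $\fa$, and \eqref{equiv}.

For (S5), let $\Gamma=o(y)$ lie in a fixed Cartan subalgebra of $\m^\theta$, and let $Y = \Gamma+O(1)$.
This subalgebra contains $s$, and is a Cartan subalgebra of $\fa^\theta$.
We have $ys+\Gamma = o(w)$ and $D_\fa(ys+\Gamma) \asymp |y|^rD_\m(\Gamma)$.
By \eqref{ball} with $\rho=1$ and $Y_\infty=0$, and by (S5) in $\fa$,
\[
T_\m(\1_{Y+B_\m}) = O\bigl(|y|^r\,c\,D_\fa(ys+\Gamma)^{-1/2}\bigr) = O\bigl(c|y|^{r/2}D_\m(\Gamma)^{-1/2}\bigr).
\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{growth}}
We prove (1) by induction on $\dim\fa$.
Put $d = d(\fa)$.

We first remove the center.
The projection of $X$ to the center of $\fa$ is determined by $\chi_\fa(X)$.
By (S2), (S3) and the $\theta$-stability of $\Sc$, there is a $\theta$-fixed central sequence $Z=o(w)$ such that every $X \in \Sc$ with $X=O(w)$ has projection $Z+O(1)$.
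If $|Z|/|z| \to \infty$, then $\LL(z)$ is empty and $T^z(f)=0$.
Otherwise we translate $T$ and $\Sc$ by $-Z$.
This preserves (S1)--(S5), and replaces $f$ by a fixed translate.
So we may assume that $Z=0$.

Let $y_n \in \mathsf Z$ be the smallest element such that $\Sc_n$ meets the ball of radius $|y_n|$ about $0$.
Then $y=o(w)$.
We claim that
\begin{equation}\label{base}
T^{ty}(f) = O(c|y|^d)
\end{equation}
for each $f$ and each sufficiently large constant $t \in \mathsf Z$.
If $y$ is bounded, this is (S5) with $\Gamma=0$.

Suppose that $y$ is a scale.
We prove \eqref{base} for $t=1$ and all $f$, which gives it for every $t$.
By a partition of unity and Lemma \ref{limit} (2), we may assume that $f$ is supported near a point of $\LL(y) \cap \fa^\theta$.
Let $s$ be the semisimple part of this point.
Since $\LL(y)$ is closed and $A$-invariant, it contains $s$.
If $s$ were central in $\fa$, it would be $0$ because $Z=0$, and this would contradict the minimality of $y$.
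So Lemma \ref{descent} applies with $\dim\m<\dim\fa$.
By the induction hypothesis,
\[
T^y(f) = T_\m^y(f') = O\bigl(c|y|^{r/2}|y|^{d(\m)}\bigr) = O(c|y|^d).
\]
This proves \eqref{base}.

If $z=o(y)$, then $\LL(z)$ is empty and $T^z(f)=0$.
If $z \asymp y$, the result follows from the case $t=1$ above, applied to a fixed dilate of $f$.
It remains to treat $y=o(z)$.
By Lemma \ref{limit} (3), the identity \eqref{germ} holds at every scale $z'=O(z)$ with $y=o(z')$.
Apply it to $f$ and to the finitely many functions $\tau f_\oo$.
By $(*)$, there is a constant $t \in \mathsf Z$ such that these identities hold for all $z' \in \mathsf Z$ with $|ty| \leq |z'| \leq |z|$.
By \eqref{homog}, the identity for $\tau f_\oo$ reads
\[
T^{\varpi^{-2}z'}(f_\oo) = q^{\dim\oo}\,T^{z'}(f_\oo).
\]
Iterating it, we obtain
\[
T^z(f) = \sum_{\oo \subset \NN'}\mu_\oo(f)\,\Bigl|\frac{z}{ty}\Bigr|^{\frac12\dim\oo}\,T^{ty}(f_\oo).
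\]
Every $\oo \subset \NN'$ has dimension at most $2d$.
Hence \eqref{base} gives $T^z(f) = O(c|z|^d)$.
\qed

\end{document}
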